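\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\osc}{\operatorname{osc}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Reading the unknotting number from twist regions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the unknotting number of every link can be read from any of its diagrams, up to multiplicative and additive constants that depend only on the number of twist regions. The estimate is the output of a greedy algorithm on a weighted graph. In particular, for a fixed number of twist regions, the unknotting number of a highly twisted link grows at least linearly with the number of crossings per twist region.
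\end{abstract}

\maketitle

\section{Introduction}

The \emph{unknotting number} $u(K)$ of a link $K\subset S^3$ is the least number of crossing changes that turn $K$ into a trivial link. Although it is defined by diagrams, a given diagram seems to say little about it. A minimal diagram may require too many crossing changes \cite{Bleiler}, and every nontrivial knot has diagrams that require arbitrarily many \cite{Taniyama}. By contrast, much of the geometry of a link complement can be estimated from the twist regions of one diagram. The purpose of this paper is to do the same for the unknotting number.

We use the terminology of Blair, Futer, and Tomova \cite{BFT}. A \emph{twist region} of a diagram $D$ is a maximal string of bigons arranged end to end, or a crossing that meets no bigon. Twist regions are assumed to be alternating. The \emph{twist number} $t(D)$ counts the twist regions, and the \emph{height} $h(D)$ counts the crossings in the shortest one. The diagram is \emph{prime} if no simple closed curve meeting it in two edge points has crossings on both sides. It is \emph{twist--reduced} if no simple closed curve meets it only in two crossings from different twist regions.

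Large height has strong consequences for a connected, prime, twist--reduced diagram with $t(D)\geq 2$. Futer and Purcell proved that the link is hyperbolic if $h(D)\geq 6$ \cite{FP}; see \cite{LMP} for height $3$. Under the same hypothesis, Blair, Futer, and Tomova proved that a closed, essential, meridionally incompressible surface in the complement has Euler characteristic at most $5-h(D)$ \cite{BFT}. Our first result says that height also bounds the unknotting number linearly.

\begin{theorem}\label{thm:height}
For every $t\geq 2$ there is a constant $c(t)>0$ with the following property. If a link $K$ has a connected, prime, twist--reduced diagram $D$ with $t$ twist regions and $h(D)\geq 6$, then
$$u(K)\;\geq\; c(t)\,h(D).$$
\end{theorem}

No assumption is made on the signs of the twist regions or the orientations of their strands. Theorem \ref{thm:height} is a special case of a two--sided estimate that holds for all diagrams. We need a few more definitions to state it.

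A \emph{twist box} is a rectangle in which the diagram is a two--string braid. Its \emph{ends} are the two sides met by the link, and its \emph{weight} is its number of right--handed half twists, which may be negative. Suppose that all crossings of $D$ lie in disjoint twist boxes, for instance one for each twist region. The \emph{pattern} of $D$ is the cubic graph $\Gamma$ with a vertex for each end of a twist box, and with two kinds of edges. A \emph{box} joins the two ends of a twist box, and carries its weight. A \emph{strand} is an arc of $D$ that runs between ends, outside the twist boxes. For each box we also record how the two strands at one end continue to the two strands at the other. To \emph{delete} a box, erase it together with its two vertices, splice the strands as recorded, and discard any circles without vertices.

Now empty the pattern by repeatedly applying the first of these rules that is available.
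\begin{enumerate}
\item[(R1)] If a box separates its component of $\Gamma$, delete it.
\item[(R2)] If two boxes together separate a component of $\Gamma$, add the weight of the first to that of the second, and delete the first.
\item[(R3)] Delete a box whose weight $n$ has least absolute value, and pay $|n|$.
\end{enumerate}
Let $\eta(D)$ be the total amount paid. Ties may be broken in any way.

\begin{theorem}\label{thm:main}
For every $t$ there is a constant $C=C(t)$ with the following property. If $D$ is any diagram of a link $K$ whose crossings lie in $t$ twist boxes, then
$$\frac{\eta(D)}{C}-1\;\leq\; u(K)\;\leq\;\frac{\eta(D)}{2}+C.$$
\end{theorem}

The upper bound is elementary. The lower bound says that no unknotting sequence, however complicated its intermediate links, does better than the greedy one by more than a bounded factor. For hyperbolic alternating links \cite{Lackenby}, and for the links of Theorem \ref{thm:height} with $h(D)\geq 7$ \cite{FKP}, the volume bounds the twist number of the relevant twist--reduced diagram. For these diagrams the constants depend only on the volume.

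As an example, take the pretzel knot $P(p_1,\dots,p_t)$ with $t$ and all $p_i$ odd. At each stage the pattern is a prism or a M\"obius ladder, and (R3) applies until one box is left. Hence $\eta=\sum|p_i|-\max|p_i|$, whatever the signs. These knots have genus at most $(t-1)/2$, so no invariant that is bounded by the slice genus can prove Theorem \ref{thm:main}.

Brittenham and Hermiller showed that unknotting number is not additive \cite{BH}. Theorem \ref{thm:main} limits the failure.

\begin{corollary}\label{cor:sum}
For every $t$ there is $c'(t)>0$ such that $u(K\#K')\geq c'(t)\,\big(u(K)+u(K')\big)$ for all knots $K,K'$ that have diagrams with at most $t$ twist regions.
\end{corollary}

Unlike the constants in \cite{BFT}, ours depend on $t$ and are not explicit. We do not know whether $c(t)$ in Theorem \ref{thm:height} can be taken independent of $t$.

The closest earlier statement that we know is due to Baker, Miyazawa, and Motegi \cite{BMM}, who determined the growth rate of $u$ when a fixed link is twisted along one circle. Theorem \ref{thm:main} lets all twist regions vary independently, and detects growth that is absent when any one of them varies alone. Bounds on $u$ that go beyond the slice genus have come from torsion in knot Floer homology \cite{AE}, among other sources. The closest in method is the work of Daemi and Scaduto \cite{DS}, who used the Chern--Simons filtration on singular instanton homology; see also \cite{IPT}. We use its finite--dimensional counterpart, the symplectic action on a space of $SU(2)$ representations of a bridge sphere. Such spaces have been studied in knot theory by Lin \cite{Lin} and by Wehrheim and Woodward \cite{WW}. That braiding acts on them by Hamiltonian flows is due to Goldman \cite{Goldman} and Treloar \cite{Treloar}. Strong twisting is also a known source of lower bounds in Hofer geometry \cite{PS}.

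The proof runs as follows. In Section \ref{sec:patterns}, we show that the pattern determines $u(K)$ up to a bounded error. In Section \ref{sec:flows}, we prove that every $3$--edge--connected pattern carries an infinitesimally rigid configuration of vectors in $\R^3$. In Section \ref{sec:polygons}, we attach to a bridge sphere two Lagrangians in a space of spherical polygons with short sides of length $\alpha$. A crossing change moves one Lagrangian by a Hamiltonian of size at most $5\alpha$, while a box of weight $n$ winds a Lagrangian into a spiral of slope $n\alpha$.

Section \ref{sec:spirals} shows that the intersections created by steep spirals cannot be removed by a small Hamiltonian. The estimate is independent of the slopes and of the dimension. This matters, because the weights may have very different sizes and an unknotting sequence may need arbitrarily many bridges. In Section \ref{sec:proofs}, we take $\alpha$ proportional to $1/h$, and use the rigid configuration to verify the hypotheses of that estimate.

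\section{Patterns and their models}\label{sec:patterns}

Throughout, \emph{bounded} means bounded in terms of $t$, an upper bound for the number of boxes. Abstractly, a pattern is a cubic graph with a perfect matching of boxes, each with an integer weight and a rule for continuing the strands. Loops and multiple edges are allowed. Deleting a box can destroy planarity, so patterns need not be planar.

\begin{define}
A \emph{model} of a pattern $\Gamma$ is a link diagram with one twist box for each box of $\Gamma$, in which the link runs between and through the twist boxes as $\Gamma$ prescribes. There may be crossings outside the twist boxes, and components that miss them. The model has \emph{defect} at most $q$ if there are at most $q$ crossings outside the twist boxes, and the weight of each twist box is within $q$ of the weight in $\Gamma$.
\end{define}

Apart from the weights, there are finitely many patterns with at most $t$ boxes. Thus each has a model of bounded defect. We will use the evident fact that passing to a sublink does not increase $u$.

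\begin{lemma}\label{lem:models}
The unknotting numbers of two models of $\Gamma$ of defect at most $q$ differ by an amount bounded in terms of $t$ and $q$.
\end{lemma}

\begin{proof}
At most $q$ crossing changes turn the components that miss the twist boxes into split unknots, which do not affect $u$ and may be discarded. By moving crossings into or out of twist boxes, using type II Reidemeister moves, we may assume that corresponding twist boxes have equal weights. This increases the number of outside crossings by an amount depending only on $t$ and $q$.

Thicken the twist boxes to balls. There is an orientation--preserving homeomorphism of $S^3$ that takes each ball of one model to the corresponding ball of the other, by the identity or a half turn, matching the endpoints as $\Gamma$ prescribes. The tangles inside the balls then agree. The tangles outside consist of arcs with the same endpoints in a simply connected manifold, so they differ by crossing changes. Only finitely many pairs of outside tangles arise, independently of the weights.
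\end{proof}

We write $u(\Gamma)$ for the unknotting number of a model of bounded defect. It is well defined up to a bounded error.

\begin{lemma}\label{lem:moves}
Rules \textup{(R1)} and \textup{(R2)} change $u(\Gamma)$ by a bounded amount. Deleting a box of weight $n$ changes $u(\Gamma)$ by at most $|n|/2$ plus a bounded amount.
\end{lemma}

\begin{proof}
For (R1) or (R2), choose a model in which the two sides of the cut are drawn in disjoint disks, joined by one twist box or joined in a ring by two. Rotating one side through a full turn changes the weight of the first twist box by $2$, and in the second case preserves the sum of the two weights. We can therefore leave at most one crossing in the first twist box without changing the link. For an arbitrary twist box, the same is achieved by changing half of its crossings. Regarding the remaining crossing as an outside crossing gives a model of the new pattern.
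\end{proof}

Call a pattern \emph{reduced} if neither (R1) nor (R2) applies. A \emph{sum} of two patterns is formed by cutting a strand of each and joining the loose ends across. The corresponding connected sum of models is a model of the sum.

\begin{lemma}\label{lem:decompose}
A connected reduced pattern is either $3$--edge--connected, or is the sum of a smaller connected reduced pattern and a $3$--edge--connected one.
\end{lemma}

\begin{proof}
The strands form disjoint cycles, so every edge cut contains an even number of strands. Hence a reduced pattern $\Gamma$ has no separating edge, and every cut of size two consists of strands. Such a cut expresses $\Gamma$ as a sum of connected patterns. They are reduced, because a cut made of boxes in a summand is also a cut in $\Gamma$. Choose a cut of size two with one side as small as possible. A cut of size two in the resulting summand would have a side that does not contain both ends of the new strand, and this would be a smaller choice.
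\end{proof}

\section{Rigid flows}\label{sec:flows}

A \emph{flow} on a connected cubic graph assigns a vector $f(e)\in\R^3$ to each oriented edge, so that reversing an edge changes the sign and the outgoing vectors at each vertex sum to zero. If there are $2m$ vertices, then there are $3m$ edges and the flows form a vector space of dimension $3m+3$. We call $f$ \emph{rigid} if the map $f\mapsto(|f(e)|^2)_e\in\R^{3m}$ is a submersion at $f$. We count the zero vector as parallel to every vector.

\begin{lemma}\label{lem:rigid}
Let $f$ be a rigid flow.
\begin{enumerate}
\item The vectors on a cut of size three, for instance at a vertex, are pairwise non--parallel.
\item A variation of $f$ that preserves all lengths to first order is an infinitesimal rotation.
\item The vectors on a cycle of length three are linearly independent.
\end{enumerate}
\end{lemma}

\begin{proof}
The vectors on a cut sum to zero. If two of the three are parallel, then all lie on a line, and the differentials of their squared lengths are dependent. This proves (1). It follows that the infinitesimal rotations give a $3$--dimensional space of variations, which is the whole kernel of the submersion. This proves (2). If the vectors on a triangle were coplanar, then circulating a normal vector around the triangle would preserve all lengths to first order. This variation vanishes at a vertex off the triangle, so by (1) it is not an infinitesimal rotation.
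\end{proof}

\begin{prop}\label{prop:flow}
Every $3$--edge--connected pattern has a rigid flow in which each strand carries a unit vector, and no box carries a vector parallel to that of a strand.
\end{prop}

The inductive step below is dual to Whiteley's vertex splitting \cite{Whiteley}. The additional difficulty is to keep all the strands of equal length.

\begin{proof}
We work with a larger class of graphs. Let $\Gamma$ be a $3$--edge--connected cubic graph with a family of disjoint cycles, whose edges are called strands. Call the other edges boxes, and call a vertex \emph{bare} if it meets no strand. Let $\Gamma^+$ be obtained by expanding each bare vertex into a triangle of strands. A flow on $\Gamma^+$ amounts to a flow on $\Gamma$ together with a circulation around each new triangle.

Say that a flow on $\Gamma^+$ is \emph{good} if it is rigid, the strands carry pairwise non--parallel unit vectors at distance less than $1/10$ from $\pm(0,0,1)$, and the boxes carry vectors of length less than $1/10$. The vector on a box is then a nonzero difference of two unit vectors near the same pole. It is orthogonal to their sum, hence is not parallel to the vector on any strand. So it suffices to prove that $\Gamma^+$ has a good flow. We use induction on the number of vertices of $\Gamma$.

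Suppose $\Gamma$ has two vertices. If it has two strands, give them distinct unit vectors close to a pole. Otherwise $\Gamma^+$ is a triangular prism. Give one triangle the vertices of a small equilateral triangle on the unit sphere, centered at a pole. Give the other triangle, oppositely oriented, their reflections in the horizontal plane. This flow is rigid, because the three box vectors are not collinear and the three vectors on each triangle are independent. It is good.

Now suppose that $\Gamma$ has at least four vertices, so that it has no multiple edges. Write $\partial A$ for the set of edges leaving a vertex set $A$. Choose $A$ minimal subject to $|A|\geq2$ and $|\partial A|=3$; the complement of a vertex shows that such sets exist. Then $A$ spans a connected subgraph, and $|A|$ is odd.

We claim that an edge $e$ with both ends in $A$ lies in no cut of size three, except those surrounding a vertex. Suppose $e\in\partial B$ and $|\partial B|=3$. After replacing $B$ by its complement if necessary, $A\cap B$ is nonempty and has even size. Then $|\partial(A\cap B)|$ is even, hence at least $4$. Since $|\partial(A\cap B)|+|\partial(A\cup B)|\leq 6$, the set $A\cup B$ contains every vertex. Thus the complement of $B$ is a proper subset of $A$, and by minimality it is one vertex.

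If every edge inside $A$ is a strand, then every vertex of $A$ meets $\partial A$, and $A$ spans a triangle of strands. Contracting it to a bare vertex does not change $\Gamma^+$, and we are done by induction.

Otherwise, let $e=v_1v_2$ be a box inside $A$, chosen with an endpoint that is not bare if possible. Remove $e$ and suppress $v_1$ and $v_2$, obtaining a cubic graph $\Gamma'$ with distinct edges $g_1,g_2$ running through the former vertices. A cut of size at most two in $\Gamma'$ would give a cut in $\Gamma$ forbidden by the claim. So $\Gamma'$ is $3$--edge--connected, and $(\Gamma')^+$ has a good flow $f$. Put $f_i=f(g_i)$.

\smallskip
\underline{\emph{Step 1:}} \emph{We may assume that $f_1$ and $f_2$ are not parallel.} This is automatic unless $v_1$ and $v_2$ are both bare. In that case the choice of $e$ and the connectivity of $A$ force every vertex of $A$ to be bare. The set $A'=A\smallsetminus\{v_1,v_2\}$ has $|\partial A'|=3$ in $\Gamma'$, and each $g_i$ has an end in $A'$. If $g_1$ and $g_2$ lie in a common cut of size three, Lemma \ref{lem:rigid}(1) applies. If not, one of them, say $g_1$, lies inside $A'$. Moreover, some cycle inside $A'$ contains $g_1$ and avoids $g_2$. For otherwise $A'$ would split into two parts joined at most by $g_1$ and $g_2$, and a part meeting at most one edge of $\partial A'$ would give a cut of size three containing both. Add a small generic circulation along this cycle. By Lemma \ref{lem:rigid}(3) and the implicit function theorem, we can restore the unit lengths on the triangles it passes by adjusting their circulations. The flow remains good, and $f_1$ is no longer parallel to $f_2$.

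\smallskip
\underline{\emph{Step 2:}} \emph{Extending the flow, with zero on $e$.} We choose a unit vector $a_i$ to run along the two strands of $\Gamma^+$ at the $i$th end of $e$. If $v_i$ is not bare, then $a_i=f_i$. If $v_i$ is bare, the third side of its triangle carries $f_i-a_i$, so $a_i$ must lie on the circle $|a|=|f_i-a|=1$. This circle has center $f_i/2$ and is perpendicular to $f_i$. Since $f$ is good, the circle contains an open arc on which $a$ and $f_i-a$ are within $1/10$ of the poles.

Put $w_0=a_1\times a_2$. We claim that for generic choices,
\begin{equation}\label{eq:generic}
w_0\cdot(f_1\times f_2)\neq0,\qquad\text{and}\qquad w_0\cdot(a_i\times f_i)\neq 0\ \text{ when $v_i$ is bare}.
\end{equation}
These expressions are analytic, so it is enough to see that they do not vanish identically. The average of the first over all choices is a positive multiple of $|f_1\times f_2|^2$. For $i=1$, the second equals $a_2\cdot\big(f_1-\frac12|f_1|^2a_1\big)$. If this vanished identically, then averaging over $a_2$ would show that $f_2\cdot a_1$ is constant on the circle, making $f_2$ parallel to $f_1$. The case $i=2$ is symmetric. A generic choice also makes the new vectors $a_i$ and $f_i-a_i$ non--parallel to each other and to all old strand vectors. Let $F_0$ be the resulting flow on $\Gamma^+\smallsetminus e$.

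\smallskip
\underline{\emph{Step 3:}} \emph{Opening the edge $e$.} Fix a cycle through $e$. Given a flow $F$ on $\Gamma^+\smallsetminus e$, a vector $w$, and a number $s$, add to $F$ the circulation $sw$ along this cycle. For $s\neq0$, this makes $(F,w)$ linear coordinates on the flows of $\Gamma^+$.

Call the two halves of each $g_i$ \emph{twins}, and likewise the two strands at each end of $e$. The vectors on twins differ by $\pm sw$. Modify the list of squared lengths as follows: divide the entry for $e$ by $s^2$, and in each pair of twins replace one entry by the difference of the two, divided by $s$. The resulting map $\Phi_s(F,w)$ is polynomial in $s$. Up to constant factors, the entries of $\Phi_0$ are
\begin{itemize}
\item the squared lengths of the flow induced on $(\Gamma')^+$;
\item $|w|^2$, $w\cdot f_1$, $w\cdot f_2$;
\item $|a_i|^2$, $|f_i-a_i|^2$, $w\cdot a_i$, for each bare $v_i$.
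\end{itemize}
Take as variables the flow on $(\Gamma')^+$, then $w$, then the free vectors $a_i$. The differential of $\Phi_0$ at $(F_0,w_0)$ is block triangular. Its first block is onto by rigidity, and the others are invertible by \eqref{eq:generic}. So for small $s\neq 0$ we can solve $\Phi_s(F,w)=\Phi_0(F_0,w_0)$ near $(F_0,w_0)$, and the solution is a rigid flow. Its strands have unit length, because $w_0\cdot a_i=0$. Twin strands are non--parallel by Lemma \ref{lem:rigid}(1). The other conditions for goodness are open.
\end{proof}

\section{Bridge spheres and spherical polygons}\label{sec:polygons}

Fix an even integer $k\geq 8$ and put $\alpha=\pi/k$. Identify $SU(2)$ with the unit $3$--sphere, and let $|g|$ denote the distance from $g$ to $1$. Our sign convention for Hamiltonian vector fields is $\omega(\,\cdot\,,X_H)=dH$. We write $\psi_H$ for the time--one map and $\osc H=\max H-\min H$.

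A \emph{marked bridge sphere} for $K$ is a sphere $S$ that divides $(S^3,K)$ into two trivial tangles $(B_0,T_0)$ and $(B_1,T_1)$, with one of its $2b\geq4$ punctures marked. Let $\beta\subset S$ be a small circle around the marked puncture, and replace that puncture by two new ones inside $\beta$. Let $M(S)$ be the space of conjugacy classes of $SU(2)$ representations $\rho$ of the resulting punctured sphere, such that $|\rho|=\pi/2$ on loops around the two new punctures and $|\rho|=\alpha$ on loops around the other $2b-1$.

Choose standard generators and take their partial products. A point of $M(S)$ then becomes a closed polygon in the $3$--sphere, up to orientation--preserving isometry. It has a chain of $2b-1$ \emph{short} sides of length $\alpha$, closed up by two sides of length $\pi/2$ that meet at the \emph{apex}. Diagonals correspond to simple closed curves. The diagonal joining the ends of the chain corresponds to $\beta$, and is called the \emph{base}. For a curve, diagonal, or side $d$, put
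$$\ell(d)=|\rho(d)|/\alpha .$$
\emph{Bending} along a diagonal rotates one part of the polygon about that diagonal. More generally, bending along a curve conjugates $\rho$ on one side by an element that commutes with its holonomy.

\begin{theorem}\label{thm:moduli}
The space $M(S)$ is a closed manifold. It has a symplectic form $\omega$, invariant under braiding of the unmarked punctures, with the following properties.
\begin{enumerate}
\item For a simple closed curve $d$, the Hamiltonian flow of $\ell(d)$ on $\{\rho(d)\neq\pm1\}$ is bending at unit angular speed. A Dehn twist along $d$ acts as bending through $\pm2\alpha\ell(d)$.
\item Triangulate the polygon by diagonals. Let $\varphi(d)\in\R/2\pi\Z$ be the dihedral angle along $d$, taken to be zero when the adjacent triangles are folded onto the same side of $d$. The functions $\ell(d),\varphi(d)$ identify the set where all triangles are non--degenerate with the product of a torus and the open polytope given by the strict spherical triangle inequalities. On this set, $\omega=\sum_d d\ell(d)\wedge d\varphi(d)$.
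\item The integral of $\omega$ over every integral $2$--cycle lies in $2\pi\Z$.
\end{enumerate}
\end{theorem}

\begin{proof}
An odd multiple of $\alpha$ is not a multiple of $\pi$, so none of our representations is abelian. Hence $M(S)$ is a smooth quasi--Hamiltonian quotient of a product of conjugacy classes \cite{AMM,Treloar}. Let $\omega_{0}$ be its Atiyah--Bott form for the basic inner product $-\operatorname{tr}(\xi\xi')/4\pi^2$, and put $\omega=(4\pi^2/\alpha)\,\omega_0$.

Statement (1) and the torus action in (2) are due to Goldman \cite{Goldman} and Jeffrey and Weitsman \cite{JW}; see \cite[Sections 4--6]{Treloar} for polygons, and \cite{KM} for the Euclidean analogue. The section $\varphi=0$ is Lagrangian because it is fixed by reflection of polygons, which is induced by an orientation--reversing homeomorphism of the punctured sphere. This gives the formula for $\omega$.

All side lengths are multiples of $\pi/k$, so the conjugacy classes are prequantizable at level $k$. Thus $k\omega_0$ is the curvature class of an equivariant line bundle over the space of representations \cite{Meinrenken}. All stabilizers are $\{\pm1\}$, so the square of this bundle descends to $M(S)$. Therefore $2k\omega_0=\omega/2\pi$ is integral.
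\end{proof}

\begin{remark}\label{rmk:fold}
Consider two adjacent triangles with common diagonal $d$. Their free vertices coincide exactly when $\varphi(d)=0$ and corresponding sides have equal length. If two sides $d',d''$ that coincide in this way are diagonals, then the triangles beyond them meet at the dihedral angle $\varphi(d')+\varphi(d'')$. The sign is positive because the parts of the polygon beyond $d'$ and $d''$ run between the same two points in opposite directions.
\end{remark}

The restriction of $\rho$ to the outside of $\beta$ is a representation of $\pi_1(S\smallsetminus K)$. Let $\Lambda_i\subset M(S)$ be the set where this restriction extends over $B_i\smallsetminus T_i$. On $\Lambda_i$ we have $\ell(\beta)=1$. The triangle at the apex is then rigid and non--degenerate, and fixing it uses up the freedom to conjugate. Thus $\Lambda_i$ is the set of representations of $\pi_1(B_i\smallsetminus T_i)$ with $|\rho|=\alpha$ on meridians and a prescribed value on $\beta$. It is a copy of $(S^2)^{b-1}$, and is invariant under bending along $\beta$.

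Each $\Lambda_i$ is Lagrangian. Indeed, after braiding, it is defined by the cancellation of $b-1$ consecutive pairs of short sides. In the triangulation by diagonals from the apex, Remark \ref{rmk:fold} shows that a dense subset of it is given by fixing one coordinate from each pair $(\ell(d),\varphi(d))$.

In the same way, $\Lambda_0\cap\Lambda_1$ is the set of representations of $\pi_1(S^3\smallsetminus K)$ with $|\rho|=\alpha$ on meridians and a prescribed value on $\beta$. For a trivial link it is a point or a product of $2$--spheres. In particular it is \emph{smoothly connected}: any two of its points are joined by a smooth path within it.

To \emph{stabilize} $S$ at a puncture is to insert a zigzag there, replacing that puncture by $2m+1$ punctures in a row. Up to isotopy, the result depends only on $m$ and on the component of $K$, since a zigzag can be slid past a maximum or minimum. Any two bridge spheres for $K$ become isotopic after stabilizations \cite{Birman,Hayashi}.

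\begin{lemma}\label{lem:crossing}
Let $S$ be a marked bridge sphere for $K$, and choose an unmarked puncture on each component. After stabilizing $S$ at these punctures, there is a smooth function $H$ on $M(S)$ such that $\osc H\leq 5\alpha\, u(K)$ and $\Lambda_0\cap\psi_H(\Lambda_1)$ is smoothly connected.
\end{lemma}

\begin{proof}
Realize $u(K)$ unknotting crossing changes by full twists along disjoint twice--punctured disks. Isotope the disks into a level sphere. Pull all maxima of $K$ above this sphere and all minima below it, avoiding the disks, and arrange that every component of $K$ meets the sphere outside the disks. This gives a bridge sphere containing the disks, which can be stabilized without disturbing them. By stable equivalence, a stabilization of $S$ contains disjoint curves $d_1,\dots,d_{u(K)}$, each bounding a twice--punctured disk, such that regluing $B_1$ by suitable Dehn twists along the $d_j$ gives a trivial link. We take the $d_j$ to miss the small disk bounded by $\beta$.

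On $\Lambda_1$ we have $\ell(d_j)\leq2$. This holds even if $d_j$ encloses the marked puncture, since $\ell(\beta)=1$. Choose a smooth function $g\colon[0,k]\to[0,5]$ that equals $\ell^2$ on $[0,2]$ and is constant near $k$. Then $\alpha\, g(\ell(d_j))$ is smooth on $M(S)$. By Theorem \ref{thm:moduli}(1), its time--one map agrees with a Dehn twist wherever $\ell(d_j)\leq 2$. These flows commute and preserve all the $\ell(d_j)$. So $H=\sum_j\pm\alpha\, g(\ell(d_j))$ takes $\Lambda_1$ to the Lagrangian of the reglued tangle.
\end{proof}

We also need the effect of connected sum and stabilization on coordinates. From now on all triangulations contain the base. The next two lemmas concern the set where all triangles are non--degenerate.

Let $S$ and $S'$ be marked bridge spheres with triangulated polygons. Form their connected sum at an unmarked puncture of $S$ and the marked puncture of $S'$. This is a marked bridge sphere for a connected sum of the links. Its polygon is obtained by removing the apex triangle of the second polygon and attaching its base along a short side of the first. Its coordinates are those of $S$ together with those of $S'$.

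\begin{lemma}\label{lem:sum}
In these coordinates, $\Lambda_i(S\#S')=\Lambda_i(S)\times\Lambda_i(S')$.
\end{lemma}

\begin{proof}
The curve along which the sum is taken bounds a once--punctured disk in each tangle. By van Kampen's theorem, a representation extends over the tangle exactly when this curve has $\ell=1$ and the restrictions to its two sides extend. The dihedral angle along the curve is unconstrained, as it is on $\Lambda_i(S')$.
\end{proof}

Next, stabilize at an unmarked puncture. A short side $q_0q_{2m+1}$ is replaced by a chain $q_0,q_1,\dots,q_{2m+1}$. Let $z$ be the third vertex of the triangle on the old side, put $e_j=zq_j$, and add $e_1,\dots,e_{2m}$ to the triangulation. For $1\leq j\leq 2m$, define
$$(x_j,y_j)=\begin{cases}\big(\ell(e_j)-\ell(e_0),\ \varphi(e_j)\big)& j\text{ even},\\ \big(\varphi(e_j),\ \ell(e_{2m+1})-\ell(e_j)\big)& j\text{ odd}.\end{cases}$$
If $e_0$ is a diagonal, replace the coordinate $\varphi(e_0)$ by $\varphi(e_0)+\varphi(e_2)+\dots+\varphi(e_{2m})$. If $e_{2m+1}$ is a diagonal, replace $\varphi(e_{2m+1})$ by $\varphi(e_1)+\varphi(e_3)+\dots+\varphi(e_{2m+1})$. Keep all other old coordinates.

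\begin{lemma}\label{lem:stabilize}
In these coordinates, the new symplectic form is the old one plus $\sum dx_j\wedge dy_j$, and the new Lagrangians are
$$\Lambda_0\times\{x_1=\dots=x_{2m}=0\}\qquad\text{and}\qquad\Lambda_1\times\{y_1=\dots=y_{2m}=0\}.$$
If all $|x_j|,|y_j|<\epsilon$, then the values of $\ell$ on the sides of each new triangle are within $\epsilon$ of $\ell(e_0)$, $\ell(e_{2m+1})$, and $1$.
\end{lemma}

\begin{proof}
The first and last assertions follow by substitution. Arrange the zigzag so that the new arcs of $T_0$ impose the conditions $q_0=q_2=\dots=q_{2m}$. By Remark \ref{rmk:fold}, these say that all $x_j$ vanish. The remaining condition is that the polygon obtained by omitting $q_1,\dots,q_{2m}$ lies in the old $\Lambda_0$. By the same remark, the dihedral angles of that polygon along $e_0$ and $e_{2m+1}$ are the two sums above. The new arcs of $T_1$ impose $q_1=q_3=\dots=q_{2m+1}$, and the argument is symmetric.
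\end{proof}

\section{Spirals and holomorphic strips}\label{sec:spirals}

In this section, $(M,\omega)$ is any closed symplectic manifold whose periods lie in $2\pi\Z$, and $\Lambda_0,\Lambda_1$ are closed, connected, simply connected Lagrangians.

\begin{define}\label{def:chart}
Let $0<\delta\leq R\leq 1/2$. Take a finite index set $\cS\sqcup\cX\sqcup\cB$ with $\cS\neq\emptyset$, and coordinates $(x_j,y_j)$, where $y_j\in\R/2\pi\Z$ for $j\in\cS\cup\cB$ and all other coordinates are real. Put
$$U=\{|x_j|<2\delta\text{ for all }j,\ \ |y_j|<2R\text{ for }j\in\cX\},\qquad U'=U\cap\{|y_j|<2R\text{ for }j\in\cS\}.$$
A \emph{spiral chart of size $(\delta,R)$} is an identification of a neighborhood of $\overline U$ with an open subset of $M$, such that $\omega=\sum dx_j\wedge dy_j$ and
\begin{align}
\Lambda_0\cap U&=\{y_j=\tau_jx_j+c_j\text{ for }j\in\cS,\quad x_j=0\text{ for }j\in\cX\cup\cB\},\label{eq:L0}\\
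\Lambda_1\cap U'&=\{y_j=0\text{ for }j\in\cS\cup\cX,\quad x_j=0\text{ for }j\in\cB\},\label{eq:L1}
\end{align}
for constants $c_j$ and $\tau_j$ with $|\tau_j|\geq8\pi/\delta$.
\end{define}

Fix such a chart, and put $\kappa=\delta R/8$. For each $a=(a_j)_{j\in\cS}$ with $|a_j|\leq\delta/2$ and $\tau_ja_j+c_j\in2\pi\Z$, the points of \eqref{eq:L1} with $x_j=a_j$ for $j\in\cS$ and $x_j=0$ for $j\in\cX$ form a torus $C_a$ of dimension $|\cB|$. It is a component of $\Lambda_0\cap\Lambda_1$, along which the intersection is clean.

Choose a compatible almost complex structure $J$ on $M$ whose metric on $U$ is
$$\sum_j \Big(\frac R\delta\,dx_j^2+\frac\delta R\,dy_j^2\Big).$$
A path in $U$ along which some $x_j$ changes by $\delta$, or some $y_j$ by $R$, has length at least $r=\sqrt{\delta R}$. A \emph{strip} is a map $w\colon\R\times[0,1]\to M$ with $w(\R\times\{i\})\subset\Lambda_i$. We use coordinates $(s,\theta)$ on its domain, and call the paths $w(s,\cdot)$ \emph{slices}.

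The sheets of $\Lambda_0$ may be arbitrarily close together, so the usual monotonicity lemma gives no uniform bound on areas. We use level curves instead.

\begin{lemma}\label{lem:gap}
A non--constant $J$--holomorphic strip $w$ with an end converging to a point of $C_a$ has area at least $\kappa$.
\end{lemma}

\begin{proof}
We may assume that the area is finite. Then each end contains a sequence of slices whose lengths tend to zero, and which converge to a point.

Let $O$ be $U$ or $U'$, and suppose that all points of $w(\R\times\{1\})$ in $O$ belong to the set \eqref{eq:L1}. Let $f$ be one of the functions $\pm x_j/\delta$, or one of the functions $\pm y_j/R$ with $j\in\cX$. We first prove the following.

\smallskip
$(*)$ \emph{If $f\circ w$ takes every value in $(1/2,1)$ at points mapped into $O$ at distance at least $r$ from its frontier, then $w$ has area at least $\kappa$.}
\smallskip

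For almost every $\lambda\in(1/2,1)$, the set $\{f\circ w=\lambda\}$ is a properly embedded $1$--manifold in $w^{-1}(O)$, with endpoints only on the boundary of the strip. By the Cauchy--Riemann equations, the coordinate conjugate to $f$ is strictly monotone along it. Let $\gamma$ be a component through one of the given points, and suppose that $w(\gamma)$ has length less than $r$. Then $w(\gamma)$ stays in a compact subset of $O$. If $\gamma$ is not compact, it crosses all distant slices in one end, so $\lambda$ is the value of $f$ at one of the two limit points above. Discarding these values, we may assume that $\gamma$ is a circle or a compact arc.

If $\gamma$ is a circle, monotonicity forces $y_j$ to change by at least $2\pi$, which is too much. If $\gamma$ is an arc and $j\in\cB$, there is nowhere for it to end, since $x_j\neq0$ on $\gamma$. If $j\in\cX$, both endpoints lie on the one Lagrangian on which $f$ can be nonzero. The conjugate coordinate vanishes there, contradicting monotonicity. Finally, if $j\in\cS$, the change in $y_j$ along $\gamma$ is nonzero and congruent to $0$ or $\pm(\tau_jx_j+c_j)$ modulo $2\pi$. Hence $\tau_jx_j+c_j$ is within $R$ of $2\pi\Z$. As a condition on $\lambda$, this has period at most $1/4$ and holds on less than half of each period.

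In all cases, the level set has length at least $r$ for a set of $\lambda$ of measure at least $1/8$. Since $|\nabla f|=1/r$, the coarea formula shows that the area is at least $r^2/8=\kappa$. This proves $(*)$.

Now suppose that the area is less than $\kappa$. Follow $w(\R\times\{1\})$ from the end at $C_a$. It stays in the set \eqref{eq:L1} at least until some $|x_j|$ reaches $\delta$. By $(*)$ with $O=U'$, this never happens. So we may also apply $(*)$ with $O=U$. Following any path from the same end, we conclude that the whole strip stays in the region where $|x_j|<\delta$ for all $j$ and $|y_j|<R$ for $j\in\cX$.

Lift $w$ to the universal cover of $U$. Its projection to each $(x_j,y_j)$--plane has boundary on two straight lines, which either cross or are both equal to $\{x_j=0\}$. In the first case take the radial primitive of $dx_j\wedge dy_j$ centered at the crossing, and in the second take $x_j\,dy_j$. The primitive vanishes on the lines, and its integral over the short slices tends to zero. By Stokes' theorem $w$ has area zero, so it is constant.
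\end{proof}

The next lemma is a form of Chekanov's theorem \cite{Chekanov}, and we follow the proof given by Oh \cite{Oh}. It uses Gromov--Floer compactness, and two standard facts about a clean component $C$ of $\Lambda_0\cap\Lambda_1$ \cite{Pozniak,Schmaeschke}. First, a holomorphic half--strip of finite energy in a small neighborhood of $C$ converges exponentially to a point of $C$, uniformly when the energy is small. Second, the Floer equation for strips with ends on $C$ is Fredholm in Sobolev spaces with small exponential weights.

For a time--dependent Hamiltonian $H$, a \emph{chord} is a trajectory $\gamma\colon[0,1]\to M$ of $X_H$ from $\Lambda_0$ to $\Lambda_1$. Homotopies will be taken through paths from $\Lambda_0$ to $\Lambda_1$, and the \emph{area} of a homotopy is the integral of $\omega$ over it.

\begin{lemma}\label{lem:chord}
Suppose that $H\colon[0,1]\times M\to[0,E]$ with $E<\kappa$, and let $p\in C_a$. Then the constant path at $p$ is joined to a chord by a homotopy whose area has absolute value less than $\kappa$.
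\end{lemma}

\begin{proof}
Choose a smooth family of cutoff functions $\chi_T\colon\R\to[0,1]$ for $T\geq0$, supported in $[-T-1,T+1]$ and monotone on either side of $0$. We require that $\chi_0=0$, and that $\chi_T=1$ on $[-T,T]$ when $T\geq1$. Consider the strips that satisfy
\begin{equation}\label{eq:floer}
\partial_sw+J\big(\partial_\theta w-\chi_T(s)X_H\big)=0,\qquad w(-\infty)=p,\qquad w(+\infty)\in C_a,
\end{equation}
and are homotopic to the constant strip through strips with such ends. Their area is zero, so
\begin{equation}\label{eq:energy}
\int|\partial_sw|^2=\int\chi_T'(s)\,H(\theta,w)\,ds\,d\theta=I_--I_+\leq E.
\end{equation}
Here $I_-$ and $I_+$ are the integrals of $|\chi_T'|H$ over $s\leq0$ and $s\geq0$, and both lie in $[0,E]$.

We claim that the set of solutions with $T\leq T_0$ is compact. Since the $\Lambda_i$ are simply connected, non--constant holomorphic spheres and disks have area at least $2\pi>E$. So there is no bubbling. Let $N$ be a small neighborhood of $C_a$ whose closure contains no other points of $\Lambda_0\cap\Lambda_1$. Suppose that, for a sequence of solutions, the first or last slice not contained in $N$ escapes to infinity. After translation, we obtain in the limit a non--constant holomorphic strip of area at most $E$ with an end on $C_a$. The same happens if a definite amount of energy escapes to infinity inside $N$. Both contradict Lemma \ref{lem:gap}. Hence the solutions decay uniformly at their ends, and the claim follows.

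For $T=0$, the only solution is the constant strip at $p$, by \eqref{eq:energy}. The linearization there is an isomorphism. Indeed, it is a sum of Cauchy--Riemann operators with constant boundary lines, and the kernel of constants in each $\cB$--direction is removed by the condition $w(-\infty)=p$. If \eqref{eq:floer} had no solution for $T=T_0$, a small perturbation of the Fredholm section would produce a compact $1$--manifold with one boundary point. So there is a solution $w_T$ for every $T$.

For $T\geq1$, choose $s_T\in[-T,T]$ such that $\int_0^1|\partial_\theta w_T-X_H|^2\,d\theta\leq E/2T$ at $s=s_T$. As $T\to\infty$, these slices have bounded length, and a subsequence converges uniformly to a chord. The area of the part of $w_T$ with $s\leq s_T$ is
$$\int_{s\leq s_T}|\partial_sw_T|^2\;-\;I_-\;+\;\int_0^1H\big(\theta,w_T(s_T,\theta)\big)\,d\theta .$$
By \eqref{eq:energy}, this lies in $[-E,E]$. A short homotopy from the slice to the chord adds an area that tends to zero.
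\end{proof}

\begin{prop}\label{prop:spiral}
Suppose that $(\Lambda_0,\Lambda_1)$ has a spiral chart of size $(\delta,R)$. If $H$ is a time--dependent Hamiltonian such that $\Lambda_0\cap\psi_H(\Lambda_1)$ is smoothly connected, then $\osc H\geq\delta R/8$.
\end{prop}

\begin{proof}
Suppose not. Pass to the inverse isotopy and add a constant. We obtain a Hamiltonian $H$ with values in $[0,E]$, where $E<\kappa$, any two of whose chords $\gamma,\gamma'$ are joined by a smooth family of chords. Such a family has area $\int_0^1\big(H(\theta,\gamma')-H(\theta,\gamma)\big)\,d\theta\in[-E,E]$. By Lemma \ref{lem:chord}, the constant paths at any two points of the tori $C_a$ are therefore joined by a homotopy whose area has absolute value less than $3\kappa$.

Choose $a$ with all $|a_j|\leq\pi/|\tau_j|\leq\delta/8$, and a point $p\in C_a$. Fix one $j\in\cS$ and put $\tau=|\tau_j|$. Let $m$ be the least positive integer for which
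$$Q=4\pi^2m^2/\tau\;\geq\;\delta R,$$
and put $d=2\pi m/\tau$. If $m=1$, then $Q\leq\pi\delta/2$ and $d\leq\delta/4$. If $m\geq2$, then $Q<4\delta R$ and $d=Q/2\pi m\leq\delta/4$. In either case $Q\in[\delta R,1]$. Let $p_\pm$ be obtained from $p$ by adding $\pm d$ to $x_j$. These points also lie on tori $C_{a'}$.

Let $\sigma_\pm$ be the loop in the $(x_j,y_j)$--annulus that follows the spiral from $p$ to $p_\pm$, and returns along $y_j=0$. A homotopy from $p$ to $p_\pm$ is a $2$--chain bounded by a path in $\Lambda_0$ and a path in $\Lambda_1$. Since the $\Lambda_i$ are simply connected and Lagrangian, we can change this boundary to $\sigma_\pm$ without changing the area. Thus $\sigma_++\sigma_-$ bounds a chain whose area has absolute value less than $6\kappa<\delta R$.

On the other hand, $\sigma_+$ and $\sigma_-$ wind $m$ times around the annulus in opposite directions. So their sum bounds a chain in the annulus, of area
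$$\int_{\sigma_++\sigma_-}(x_j-a_j)\,dy_j=\tau_jd^2=\pm Q.$$
The two areas must agree modulo $2\pi$, which is impossible.
\end{proof}

\section{Counting crossing changes}\label{sec:proofs}

We now build spiral charts from rigid flows. Let $\Gamma$ be a $3$--edge--connected pattern with $t$ boxes of weights $n_1,\dots,n_t$, and let $e_*$ be one of its strands. Take a sphere with punctures $*,0,1,\dots,4t$ in a row, where $*$ is marked.

The tangle $T_0$ has one arc from $*$ to $0$. For each $i$, it also has nested arcs from $4i-3$ to $4i$ and from $4i-2$ to $4i-1$, modified by $n_i$ half twists that interchange $4i-3$ and $4i-2$. These two arcs form the $i$th twist box. Let $T_1$ be a trivial tangle that joins the punctures according to the strands of $\Gamma$, with $e_*$ routed through the arc from $*$ to $0$. We choose $T_1$ to depend on the weights only through their parities. This is a marked bridge sphere for a model of $\Gamma$ of bounded defect.

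Denote the chain of short sides by $z,v_0,v_1,\dots,v_{4t}$, so that the side ending at $v_j$ corresponds to puncture $j$. Triangulate the polygon by the diagonals
$$a_i=v_{4i-4}v_{4i-2},\qquad a_i'=v_{4i-2}v_{4i},\qquad b_i=zv_{4i-2},\qquad d_i=zv_{4i}\qquad(1\leq i\leq t).$$
The base is $d_t$. The following $4t$ pairs $(x_j,y_j)$ satisfy $\omega=\sum dx_j\wedge dy_j$:
$$\begin{array}{ll}
\cS:&\big(\ell(a_i),\ \varphi(a_i)+\varphi(a_i')\big);\\[3pt]
\cX:&\big(\ell(a_i')-\ell(a_i),\ \varphi(a_i')\big),\quad\big(\varphi(b_i),\,-\ell(b_i)\big),\quad\text{and}\quad\big(\ell(d_i)-1,\ \varphi(d_i)\big)\text{ for }i<t;\\[3pt]
\cB:&\big(\ell(d_t)-1,\ \varphi(d_t)\big).
\end{array}$$

Let $f$ be a flow as in Proposition \ref{prop:flow}. It defines a chain $P$ of unit segments in $\R^3$: the side at a puncture is the value of $f$ on the strand through that puncture, oriented from $B_0$ into $B_1$. In $P$ we have $v_{4i}=v_0$ for all $i$, and $a_i$ is, up to sign, the vector on the $i$th box. The triangles of $P$ that do not contain $z$ are non--degenerate by Lemma \ref{lem:rigid}(1). Those that contain $z$ are non--degenerate because $f(e_*)$ is not parallel to a box vector. So all our coordinates except $\varphi(d_t)$ make sense for $P$, with Euclidean length in place of $\ell$. The $x_j$ with $j\in\cX\cup\cB$ vanish at $P$. Subtract constants from the others so that they vanish at $P$ too. For $R>0$, put
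$$N_R=\{|x_j|<4R\text{ for all }j,\ \ |y_j|<4R\text{ for }j\in\cX\},\qquad N_R'=N_R\cap\{|y_j|<4R\text{ for }j\in\cS\}.$$

\begin{lemma}\label{lem:chart}
If $R$ is sufficiently small, and then $\alpha$ is sufficiently small, the following hold.
\begin{enumerate}
\item The coordinates identify $N_R$ with an open subset of $M(S)$.
\item On $N_R$, the Lagrangian $\Lambda_0$ is given by the equations \eqref{eq:L0}, where the $|\tau_j|$ are the numbers $|n_i|\alpha$.
\item On $N_R'$, the Lagrangian $\Lambda_1$ is given by $x_j=0$ for $j\in\cB$ and $y_j=\partial W/\partial x_j$ for $j\in\cS\cup\cX$. Here $W$ is a function of a bounded number of the $x_j$ with $j\in\cS\cup\cX$. It has bounded second derivatives, $W(0)=0$, and $\nabla W(0)=O(\alpha)$.
\end{enumerate}
The thresholds and bounds depend only on $t$.
\end{lemma}

\begin{proof}
Statement (1) follows from Theorem \ref{thm:moduli}(2), because the triangles of $P$ and the apex triangle are non--degenerate.

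For (2), suppose first that all $n_i=0$. Then $\Lambda_0$ is defined by $v_{4i}=v_{4i-4}$ and $v_{4i-1}=v_{4i-3}$. By Remark \ref{rmk:fold}, the first conditions say that $x_j=0$ for $j\in\cX\cup\cB$, and the second then say that $\varphi(a_i)+\varphi(a_i')=0$. A half twist preserves the side lengths of the triangle cut off by $a_i$, so it acts as bending along $a_i$ through an angle that depends only on $\ell(a_i)$. Its square is a Dehn twist, so this angle is $\pm\alpha\ell(a_i)$ plus a fixed multiple of $\pi$. Applying $n_i$ half twists gives (2).

For (3), recall that $\Lambda_1$ lies in $\{\ell(d_t)=1\}$ and is invariant under changing $\varphi(d_t)$. So we may ignore the pair in $\cB$. The group of $T_1$ is free on $2t+1$ meridians. Send them to $\exp(\alpha\xi_0),\dots,\exp(\alpha\xi_{2t})$, where the $\xi_l$ are unit imaginary quaternions. The loop around each puncture is a fixed conjugate of one of these meridians or its inverse. Hence the chain, written in exponential coordinates and magnified by $1/\alpha$, depends smoothly on $(\alpha,\xi)$ up to and including $\alpha=0$. At $\alpha=0$ it is a Euclidean chain with sides $\pm\xi_l$, and every $\xi_l$ occurs. Let $\xi^0$ be the value that gives $P$. Near $(0,[\xi^0])$, the vectors $x=(x_j)_{j\in\cS\cup\cX}$ and $y=(y_j)_{j\in\cS\cup\cX}$ are smooth functions of $\alpha$ and of
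$$[\xi]\in(S^2)^{2t+1}/SO(3).$$
This quotient is a manifold near $[\xi^0]$, of dimension $4t-1=|\cS\cup\cX|$.

We claim that for $\alpha=0$, the differential of $[\xi]\mapsto x$ at $[\xi^0]$ is injective. Consider a variation of $\xi^0$ that preserves the $x_j$ with $j\in\cX$ to first order. It also preserves $\ell(d_t)=1$. By Remark \ref{rmk:fold}, it preserves the equations $v_{4i}=v_{4i-4}$ to first order. These say that the four vectors leaving each twist box sum to zero. Adding them shows that the two parts of $e_*$ carry the same vector. So we have a variation of the flow $f$ that preserves the lengths of the strands. If it also preserves the $x_j$ with $j\in\cS$, then it preserves the lengths of the boxes. By Lemma \ref{lem:rigid}(2) it is an infinitesimal rotation, which proves the claim.

By the inverse function theorem with parameter, the points of $\Lambda_1$ with $[\xi]$ near $[\xi^0]$ form a graph $y=G_\alpha(x)$ over a fixed cube. Here $G$ is smooth in $(\alpha,x)$ and $G_0(0)=0$. Since $\Lambda_1$ is Lagrangian, $G_\alpha=\nabla W$ for a function $W$ as in (3).

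No other points of $\Lambda_1$ lie in $N_R'$ when $R$ and $\alpha$ are small. Otherwise, letting both tend to zero, we would obtain a Euclidean chain with the same coordinates as $P$ but with $[\xi]\neq[\xi^0]$. This is impossible, because the coordinates determine the chain up to orientation--preserving isometry, and the chain determines $\xi$. Finally, only finitely many choices of $T_1$ and $f$ are needed for each $t$, so all constants depend only on $t$.
\end{proof}

\begin{prop}\label{prop:reduced}
There is a constant $C_1=C_1(t)$ with the following property. If $\Gamma$ is a nonempty reduced pattern with at most $t$ boxes, and all its weights have absolute value at least $h$, then $h\leq C_1\,(u(\Gamma)+1)$.
\end{prop}

\begin{proof}
By passing to a sublink, we may assume that $\Gamma$ is connected. We may also assume that $h$ is larger than any given function of $t$. By Lemma \ref{lem:decompose}, $\Gamma$ is built by summing $3$--edge--connected patterns, one at a time. Give each summand the bridge sphere constructed above. For each summand after the first, let $e_*$ be the strand along which it is attached. Sum the bridge spheres as in Lemma \ref{lem:sum}. Every link component has unmarked punctures at which it crosses the sphere in each direction, so we can realize the required connected sums. We obtain a marked bridge sphere for a link $K$ that has a model diagram for $\Gamma$ of bounded defect.

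Stabilize this sphere as in Lemma \ref{lem:crossing}. This takes place at no more than $2t$ punctures, although the zigzags may be arbitrarily long. Put the new coordinates of Lemma \ref{lem:stabilize} into $\cX$. By Lemmas \ref{lem:sum} and \ref{lem:stabilize}, the three conclusions of Lemma \ref{lem:chart} hold for the resulting sphere, with $W$ the sum of the functions for the summands. The constants still depend only on $t$. In particular, on $N_R$ every triangle other than the apex triangle has its values of $\ell$ within a bounded multiple of $R$ of those of a triangle in one of the chains $P$. So $R\leq1/2$ can be fixed independently of the zigzags.

Next we flatten $\Lambda_1$. There is a bounded $A\geq1$ such that, whenever $\alpha\leq\delta\leq R$, we have $|\nabla W|\leq A\delta$ and $|W|\leq A\delta^2$ on the cube where all $|x_j|\leq3\delta$. Put $\delta=R/32A$. Choose an even integer $k$ with
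$$\delta h/16\;\leq\; k\;\leq\;\delta h/8,$$
and let $\alpha=\pi/k$. Since $h$ is large, $\alpha$ is as small as we need. Moreover, $|\tau_j|\geq h\alpha\geq8\pi/\delta$.

Take a cutoff $\chi$ with values in $[0,1]$, supported in the part of $N_R'$ where all $|x_j|<3\delta$. We require $\chi=1$ where all $|x_j|\leq2\delta$ and $|y_j|\leq3R$ for $j\in\cS\cup\cX$. Let $F=-\chi W$. Where $\chi=1$, the flow of $F$ fixes $x$ and moves $y$ with velocity $-\nabla W$, whose length is less than $R$. Therefore $\psi_F(\Lambda_1)$ satisfies \eqref{eq:L1}, and the pair $(\Lambda_0,\psi_F(\Lambda_1))$ has a spiral chart of size $(\delta,R)$. Also,
$$\osc F\leq2A\delta^2=\delta R/16.$$

Let $H$ be the function from Lemma \ref{lem:crossing}. The map $\psi_H\psi_F^{-1}$ is generated by a time--dependent Hamiltonian of oscillation at most $\osc H+\osc F$. It takes $\psi_F(\Lambda_1)$ to a Lagrangian whose intersection with $\Lambda_0$ is smoothly connected. By Proposition \ref{prop:spiral},
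$$5\alpha\,u(K)+\frac{\delta R}{16}\;\geq\;\frac{\delta R}{8},\qquad\text{hence}\qquad u(K)\;\geq\;\frac{\delta R\,k}{80\pi}\;\geq\;\frac{\delta^2R}{1280\,\pi}\,h.$$
Since $\delta$ and $R$ depend only on $t$, Lemma \ref{lem:models} completes the proof.
\end{proof}

The results stated in the introduction now follow.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $m_1,\dots,m_q$ be the successive payments, so that $q\leq t$ and $\eta(D)=\sum m_i$. The diagram $D$ is a model of the initial pattern, and the final pattern is empty. Lemmas \ref{lem:models} and \ref{lem:moves} give the upper bound.

Let $\Gamma_i$ be the pattern just before the $i$th payment. It is reduced, and all its weights have absolute value at least $m_i$. By Proposition \ref{prop:reduced} and Lemma \ref{lem:moves}, there is a bounded $C_2$ such that
$$m_i\;\leq\; C_1\big(u(\Gamma_i)+1\big)\;\leq\; C_2\big(u(K)+1+m_1+\dots+m_{i-1}\big).$$
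By induction, $u(K)+1+m_1+\dots+m_i\leq(1+C_2)^i\,(u(K)+1)$. Taking $i=q$ gives the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:height}]
Use one twist box for each twist region. The pattern is a connected plane graph, so a minimal cut made of boxes gives a simple closed curve that meets $D$ only by crossing those twist boxes from side to side. If there is one box in the cut, slide the curve through a bigon. It then meets $D$ twice and has crossings on both sides, contradicting primeness. If there are two, slide the curve through one crossing of each, contradicting the hypothesis that $D$ is twist--reduced.

So the pattern is reduced, and the first payment is $h(D)$. Theorem \ref{thm:main} gives $h(D)\leq C(u(K)+1)$. Since $K$ is hyperbolic \cite{FP}, we have $u(K)\geq1$, and hence $u(K)\geq h(D)/2C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sum}]
Sum diagrams $D$ and $D'$ outside their twist boxes. In a sum of patterns, a set of boxes is a cut exactly when its part in each summand is a cut, possibly empty. Hence a run of the algorithm on $D\#D'$ restricts to runs on $D$ and $D'$, and $\eta(D\#D')=\eta(D)+\eta(D')$ for these runs. By Theorem \ref{thm:main}, $u(K)+u(K')$ is at most a bounded multiple of $u(K\#K')+1$. Finally, $u(K\#K')\geq1$ unless both knots are trivial.
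\end{proof}

\end{document}
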